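\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{conjecture*}{Conjecture}
\numberwithin{equation}{section}
\def\F{\mathbb{F}}
\def\Z{\mathbb{Z}}
\def\A{\mathbb{A}}
\def\PP{\mathbb{P}}
\def\Gm{\mathbb{G}_{\mathrm m}}
\def\cI{\mathcal{I}}
\def\cF{\mathcal{F}}
\def\cK{\mathcal{K}}
\def\cO{\mathcal{O}}
\def\fa{\mathfrak{a}}
\def\fm{\mathfrak{m}}

\begin{document}

\title{Short character sums over arbitrary intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a non-principal character modulo a prime $p$ is never close to constant on an interval of length $p^{\epsilon}$, wherever the interval lies. For characters of bounded order, this saves a constant factor in the corresponding character sums. We also show that a run of consecutive quadratic residues or non-residues has length at most $\exp(C(\log p)^{2/3}(\log\log p)^{1/3})$. This proves Vinogradov's conjecture on the gaps between non-residues and improves Burgess's bound $O(p^{1/4}\log p)$. The proof uses auxiliary polynomials and a Lefschetz theorem in \'etale cohomology.
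\end{abstract}

\maketitle

\section{Introduction}

Let $\chi$ be a non-principal Dirichlet character modulo a prime $p$, and put
$$S_\chi(M,H)=\sum_{M<n\le M+H}\chi(n).$$
The most basic question about the maximum size of these sums is for which lengths they can be essentially as large as the trivial bound $H$. For the Legendre symbol, this amounts to asking how long an interval can be while containing almost no non-residues, or almost no residues.

When $M=0$ much is known. Granville and Soundararajan \cite{GS}, Hough \cite{Hough}, Munsch \cite{Munsch}, and Dong, Zhao and Zhou \cite{DZZ} bound $\max_\chi|S_\chi(0,H)|$ from below by counts of friable integers. In particular there need be no cancellation when $H$ is a power of $\log p$. In the other direction, the Generalized Riemann Hypothesis gives $S_\chi(0,H)=o(H)$ as soon as $\log H/\log\log p\to\infty$ \cite{GS}. The zero-free half-plane recently announced in \cite{OAI} gives cancellation for $H\ge p^{\epsilon}$ without any hypothesis.

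These upper bounds use the Euler product, and say nothing about a general interval. There, the record is still held by Burgess, who proved cancellation for $H\ge p^{1/4+\epsilon}$ \cite{Bu62} and showed that $\chi$ is constant on at most $O(p^{1/4}\log p)$ consecutive integers \cite{Bu63}. Later work has made the constant explicit \cite{Tre}. To our knowledge the exponent $1/4$ has not been lowered, even under the Generalized Riemann Hypothesis. The expected answer goes back to Vinogradov.

\begin{conjecture*}
For every $\epsilon>0$, the gaps between consecutive quadratic non-residues modulo $p$ are $O_\epsilon(p^{\epsilon})$.
\end{conjecture*}

We prove this conjecture in a stronger form. Below, $C$ denotes a sufficiently large absolute constant, and $M,H$ are integers.

\begin{theorem}\label{main}
Let $r\ge2$ be an integer, $L=r^{Cr^2}$, and let $\chi$ be a non-principal character modulo a prime $p\ge L^r$. If $H\ge Lp^{1/r}$, then for every $M$ and every complex $\zeta\neq0$,
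$$\#\{M<n\le M+H:\ \chi(n)\ne\zeta\}\ge H/L.$$
\end{theorem}

For fixed $r$ this gives a non-trivial bound for all sums whose length is a power of $p$.

\begin{cor}\label{sums}
For every $\epsilon>0$ there is $c(\epsilon)>0$ such that, if $p$ is large enough in terms of $\epsilon$, $\chi$ has order $g>1$ and $H\ge p^{\epsilon}$, then
$$\max_M|S_\chi(M,H)|\le\Big(1-\frac{c(\epsilon)}{g^2}\Big)H.$$
\end{cor}

Thus residues and non-residues each fill a positive proportion of every interval of length $p^\epsilon$. Letting $r$ grow, we reach much shorter intervals.

\begin{cor}\label{runs}
If a non-principal character modulo $p$ is constant on $H$ consecutive integers, then
$$H\le\exp\big(O\big((\log p)^{2/3}(\log\log p)^{1/3}\big)\big).$$
\end{cor}

In particular, we obtain a proof that the least quadratic non-residue is $p^{o(1)}$ which makes no use of $L$-functions. The method applies equally to polynomial arguments, for which Weil's bound and completion require $H>p^{1/2}$.

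\begin{theorem}\label{poly}
Let $\chi$ have order $g>1$, and let $f\in\F_p[t]$ have $N$ distinct roots in $\overline{\F}_p$. Suppose that $f$ is not a constant times a $g$-th power. Then Theorem \ref{main} holds with $\chi(f(n))$ in place of $\chi(n)$ and with $L=(rN)^{Cr^2}$.
\end{theorem}

For example, $f=t(t+1)$ shows that the Legendre symbol changes sign $\gg_\epsilon H$ times in every interval of length $H\ge p^\epsilon$, once $p$ is large.

\begin{remark}
We do not prove that $S_\chi(M,H)=o(H)$ in these ranges.
\end{remark}

Here is the idea. An interval contains a sumset $A_0+\dots+A_r$ whose last $r$ summands have size about $p^{1/r}$. If $\chi$ is almost constant on the sumset, Euler's criterion allows us to glue certain Kummer classes into a cohomology class relative to the hyperplanes $x_i=a$, $a\in A_i$. Since $x^p-a=(x-a)^p$, this class extends to thick neighbourhoods of the hyperplanes, the factor $p$ being shared among the variables. A Lefschetz theorem then forces the class to vanish, while a local computation shows that it does not.

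The use of auxiliary polynomials together with the Frobenius map is due to Stepanov \cite{Step}. The closest earlier result that we know is the theorem of Hanson and Petridis \cite{HP}, which implies that $|A||B|\le(p-1)/2$ if $A+B$ consists of non-zero squares. Our widely separated weights and our main zero estimate come from Roth's lemma \cite{Roth} and Faltings' product theorem \cite{Fal}. The principle that Lefschetz theorems hold for neighbourhoods of non-generic sections is taken from Goresky and MacPherson \cite{GM}; see \cite{Bon} for an \'etale version.

Section 2 contains the zero estimates and the Lefschetz theorem. Section 3 proves a statement about sumsets and deduces the results above from it.

\section{Some results about polynomials and cohomology}

Let $k=\overline{\F}_p$ and let $v=(v_1,\dots,v_s)$ be a vector of positive integers. We say that $y\in k[t_1,\dots,t_s]$ \emph{vanishes to order $v$} at $b\in k^s$ if
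$$y\in\big((t_1-b_1)^{v_1},\dots,(t_s-b_s)^{v_s}\big).$$
This amounts to $v_1\cdots v_s$ linear conditions. Let $Z(y,v)$ be the set of such points $b$. We shall always have $v_i\le p$, so that $Z(y,v)$ is the common zero set of the derivatives $\partial^\nu y$ with $\nu<v$, meaning $\nu_i<v_i$ for all $i$.

The first lemma is a form of the Schwartz--Zippel lemma with multiplicities.

\begin{lemma}\label{SZ}
Let $y\neq0$, and choose $b$ uniformly in a product $A_1\times\dots\times A_s$ of finite subsets of $k$. Then $y$ vanishes to order $v$ at $b$ with probability at most $\sum_i\deg_{t_i}y/(v_i|A_i|)$. The same holds if the coefficients of $y$ are polynomials in further variables.
\end{lemma}

\begin{proof}
For all but $\deg_{t_1}y/v_1$ values of $b_1$, the coefficient of some $(t_1-b_1)^{\nu}$ with $\nu<v_1$ is non-zero. Apply induction to this coefficient.
\end{proof}

\begin{lemma}\label{wronsk}
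Let $n,K,u$ be positive integers with $u\ge2n$ and $Ku<p$. Let $0\ne y\in k[t,w]$ satisfy $\deg_ty<n$ and $\deg_wy\le Ku$, and let $c\in k$. Then $(w-b)^u$ divides $y(c-b,w)$ for at most $3nK$ values of $b$.
\end{lemma}

\begin{proof}
The coefficients of the powers of $t$ span a space $V\subset k[w]$ of dimension at most $n$. Take a basis with distinct degrees. These degrees are less than $p$, so the Wronskian of the basis is non-zero, and it has degree at most $nKu$. We have $y(c-b,w)=0$ for fewer than $n$ values of $b$. For any other $b$ in question, a non-zero element of $V$ is divisible by $(w-b)^u$, so the Wronskian vanishes at $b$ to order at least $u-n\ge u/2$.
\end{proof}

The next lemma is our version of Roth's lemma.

\begin{lemma}\label{roth}
Let $y\ne0$ have degree $d_i<p$ in $t_i$, and suppose that $d_1+\dots+d_{i-1}<v_i\le p$ for all $i$. Then every non-isolated point of $Z(y,v)$ lies on a line which is parallel to a coordinate axis and contained in $Z(y,v)$.
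\end{lemma}

\begin{proof}
Put $E_i=d_1+\dots+d_{i-1}$. We first show by induction on $s$ that if each of $\tau_1,\dots,\tau_s$ is transcendental over $k$, then $\partial^\nu y(\tau)\ne0$ for some $\nu$ with $\nu_i\le E_i$ for all $i$. The case $s=0$ is trivial.

Suppose that all these derivatives vanish. The field $k(\tau)$ has a non-zero $k$-derivation $\delta$. Let $h$ be minimal with $\delta\tau_h\ne0$. The chain rule reads
$$\delta\big(\partial^\nu y(\tau)\big)=\delta\tau_h\cdot\partial_h\partial^\nu y(\tau)+\sum_{i>h}\delta\tau_i\cdot\partial_i\partial^\nu y(\tau).$$
By induction on $\mu\le d_h$, it gives $\partial^\nu y(\tau)=0$ whenever $\nu_h=\mu$, $\nu_i\le E_i$ for $i<h$, and $\nu_i\le E_i-\mu$ for $i>h$. Since $d_h<p$, the polynomial $\partial_h^{d_h}y$ is non-zero, and it does not involve $t_h$. The case $\mu=d_h$ therefore contradicts the statement for $s-1$ variables.

Now let $Z$ be a component of $Z(y,v)$ of positive dimension. Let $J$ index the coordinates which are constant on $Z$, say $t_i=b_i$ for $i\in J$. For $\nu<v$ supported on $J$, substitute these constants in $\partial^\nu y$. The resulting polynomial in the remaining variables must be zero, by the statement just proved, applied at the generic point of $Z$. Hence $Z(y,v)$ contains the whole subspace $\{t_i=b_i,\ i\in J\}$, and the lemma follows.
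\end{proof}

We turn to \'etale cohomology. Let $\ell\ne p$ be a prime. Besides Verdier duality, we use two standard facts.
\begin{itemize}
\item \emph{Artin vanishing} \cite[VI.7.2]{Milne}: a torsion sheaf on an affine $k$-variety of dimension $m$ has no cohomology in degrees above $m$.
\item \emph{Semi-purity} \cite[VI.9.1]{Milne}: if $Z$ is closed of codimension at least $c$ in a smooth $k$-variety $S$, then $H^q_Z(S,\mu_\ell)=0$ for $q<2c$. By passage to the limit this also holds for strict localizations of $S$.
\end{itemize}

Let $x_0,\dots,x_{m-1}$ be the coordinates on $\A^m\subset(\PP^1)^m$. Let $F_i\in k[x_i]$ be non-constant, let $\cF_i$ be the ideal sheaf of its divisor of zeros, and put $\Sigma=\{\prod_iF_i=0\}$. Let $\fa\ne0$ be a vector space of polynomials of degree at most $D_i$ in $x_i$. We regard them as sections of $\cO(D_0,\dots,D_{m-1})$ and write $\cI$ for their base ideal on $(\PP^1)^m$. Let $B$ be their common zero set in $\A^m$, and put $X=\A^m\setminus B$.

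Let $W$ be the normalization of the blow-up of $(\PP^1)^m$ along the product of the ideals
$$\cI,\qquad \cI+\cF_i\quad(0\le i<m),\qquad \cI^m+\textstyle\prod_i\cF_i.$$
We keep the same letters for the ideals generated on $W$, where all the displayed ideals are invertible. They are trivial on $X$, so there is an open immersion $\iota:X\to W$. Let $W_i$ be the closed set of points of $W$ at which $\cI\not\subset\cF_i$. Since $\cI$, $\cF_i$ and $\cI+\cF_i$ are invertible,
\begin{equation}\label{tube}
\cF_i\subset\fm_\omega\cI\quad\text{at every point }\omega\in W_i,
\end{equation}
where $\fm_\omega$ is the maximal ideal. Note that $W_i\cap X=\{F_i=0\}\cap X$. Put $W^\circ=W\setminus\bigcup_iW_i$. We write $H^q(X,\Sigma)$ for the cohomology of $X$ with coefficients in $\mu_\ell$ extended by zero from $X\setminus\Sigma$.

\begin{lemma}\label{lef}
Suppose that $mD_i<\deg F_i$ for all $i$. Then the restriction map
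$$H^q_c(W^\circ,R\iota_*\mu_\ell)\longrightarrow H^q(X,\Sigma)$$
is zero for $q<m$.
\end{lemma}

\begin{proof}
Let $W'\subset W$ be the open set on which $\cI^m\subset\prod_i\cF_i$. Then $W^\circ\subset W'$ and $W'\cap X=X\setminus\Sigma$. So the map factors through $H^q_c(W',R\iota_*\mu_\ell)$, and we show that this group vanishes.

Consider $\prod_iF_i$ together with the products $y_1\cdots y_mx^\nu$, where the $y$'s run over a basis of $\fa$ and $0\le\nu_i\le\deg F_i-mD_i$. These are sections of one line bundle, and their base ideal is $\cI^m+\prod_i\cF_i$. They therefore define a morphism $W\to\PP^n$ for some $n$, and $W'$ is the inverse image of the chart $\A^n$ on which the first coordinate is non-zero. Thus $W'\to\A^n$ is proper.

Its restriction $\phi$ to $X\setminus\Sigma$ is injective, because each $x_i$ is locally a ratio of two coordinates of $\phi$. Hence $R\phi_!=\phi_!$. Now
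$$H^q_c(W',R\iota_*\mu_\ell)=H^q_c(\A^n,R\phi_*\mu_\ell),$$
and as $X\setminus\Sigma$ is smooth of dimension $m$, the right side is dual to $H^{2m-q}(\A^n,\phi_!\Z/\ell)$. The sheaf $\phi_!\Z/\ell$ is supported on an affine variety of dimension $m$. Since $2m-q>m$, Artin vanishing finishes the proof.
\end{proof}

\section{Auxiliary polynomials and non-residues in sumsets}

\subsection{A statement about sumsets}

Let $r\ge2$, $N\ge1$ and $m=r+1$. We define successively the integers
\begin{gather*}
T=16m^2,\qquad K=N(2T)^r,\qquad \kappa_1=\dots=\kappa_{r-1}=TK,\\
K_0=2^rN\prod_{i=1}^{r-1}(4\kappa_i),\qquad \kappa_r=2^rTK_0,\qquad K_1=2^rN\prod_{i=2}^{r}(4\kappa_i),\\
U=2K_0,\qquad n_0=TK_1U,
\end{gather*}
and we put $\eta=1/(n_0(2T)^r)$. All these integers, and also $1/\eta$, are at most $(rN)^{O(r^2)}$. Moreover $K\le K_0\le K_1$ and $TK\le\kappa_i\le K_1$ for every $i$.

Assume that $p\ge Un_0^r$, and set
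$$R=\lfloor(p/U)^{1/r}\rfloor,\qquad u_0=1,\qquad u_i=UR^{i-1},\quad n_i=\kappa_iR\quad(1\le i\le r).$$
Then $n_i\le p$ for all $i$, and
\begin{equation}\label{sizes}
R\ge n_0,\qquad Ru_r\le p\le2^rRu_r.
\end{equation}

\begin{prop}\label{sumset}
Let $\ell$ be a prime dividing $p-1$. Let $f\in\F_p[t]$ have $N$ distinct roots in $k$, one of which, $\alpha$, has multiplicity prime to $\ell$. Let $A_i\subset\F_p$ have $n_i$ elements for $0\le i\le r$. Call $a\in A_0\times\dots\times A_r$ \emph{bad} if $f(a_0+\dots+a_r)$ is not a non-zero $\ell$-th power in $\F_p$. Then the proportion of bad points exceeds $\eta$.
\end{prop}

\subsection{Proof of Proposition \ref{sumset}}

Suppose that the proportion is at most $\eta$. Indices are taken modulo $m$, and we put
$$w_j=x_{j-1}+x_j\quad(1\le j\le r),\qquad w_0=x_r^p+x_0.$$
Let $\pi_j:\A^m\to\A^r$ be the map with coordinates $w=w_j$ and $x_i$ for $i\ne j-1,j$. It is surjective, with fibres of dimension one. Let $v^{(j)}$ be the vector of orders which assigns $u_j$ to $w$ and $u_i$ to each of these $x_i$.

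\medskip
\noindent\emph{Step 1: the auxiliary polynomials.}
For each $j$ we choose a non-zero polynomial $y_j$ on $\A^r$ which vanishes to order $2v^{(j)}$ at all points with
$$x_i\in A_i\quad(i\ne j-1,j),\qquad f\Big(w+\sum_{i\ne j-1,j}x_i\Big)=0,$$
and whose degrees satisfy
\begin{align*}
\deg_wy_j&\le Ku_j,&\deg_{x_i}y_j&\le n_iu_i/T&&(2\le j\le r),\\
\deg_wy_j&\le K_ju_j,&\deg_{x_i}y_j&\le Ru_i/4=n_iu_i/(4\kappa_i)&&(j=0,1).
\end{align*}
There are $2^rNu_j\prod_{i\ne j-1,j}n_iu_i$ linear conditions. By the definitions of $K$, $K_0$ and $K_1$ there are more coefficients than this, so $y_j$ exists.

Let $\pi_*$ be the projection to $(x_1,\dots,x_r)$, and put $v^{(*)}=(u_1,\dots,u_r)$. We also choose a non-zero $y_*(x_1,\dots,x_r)$, of degree at most $n_iu_i/T$ in $x_i$, which vanishes to order $2v^{(*)}$ at the images of all bad points. This is possible because the number of conditions is at most
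$$2^r\eta n_0\prod_{i\ge1}n_iu_i=\prod_{i\ge1}(n_iu_i/T).$$

For $j\in\{0,\dots,r,*\}$, let $\fa_j$ be the span of the polynomials $(\partial^\nu y_j)\circ\pi_j$ with $\nu<v^{(j)}$. Its zero set is $B_j=\pi_j^{-1}Z(y_j,v^{(j)})$. Every element of $\fa_j$ has degree at most $n_iu_i/T$ in each $x_i$. This is clear except for the variable $x_{j-1}$, where it follows from
$$Ku_j=\frac{n_{j-1}u_{j-1}}T\quad(2\le j\le r),\qquad K_1u_1=\frac{n_0u_0}T,\qquad pK_0\le\frac{n_ru_r}T.$$

Let $\fa$ be the span of all products of one element from each of these $m+1$ spaces. We use the notation preceding Lemma \ref{lef}, with
$$F_i=\prod_{a\in A_i}(x_i-a)^{u_i},\qquad D_i=(m+1)n_iu_i/T.$$
Then $B=B_0\cup\dots\cup B_r\cup B_*$, and $mD_i<n_iu_i=\deg F_i$.

\medskip
\noindent\emph{Step 2: a point near which $B$ is small.}
Choose $(a_1,\dots,a_r)$ uniformly in $A_1\times\dots\times A_r$, and put
$$P=(\alpha-a_1-\dots-a_r,\ a_1,\dots,a_r).$$
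We claim that with positive probability
\begin{equation}\label{goodP}
P\notin B_*\qquad\text{and}\qquad\dim_PB\le1.
\end{equation}
By Lemma \ref{SZ}, $P\in B_*$ with probability at most $r/T$.

Let $2\le j\le r$, and first choose the $a_i$ with $i\ne j-1,j$. By Lemma \ref{SZ}, except with probability $r/T$, some derivative of $y_j$ in these variables, of orders less than the $u_i$, specializes to a non-zero polynomial $y(x_0,w)$. Let $c$ be $\alpha$ minus the sum of the chosen $a_i$. If $P\in B_j$, then $(w-b)^{u_j}$ divides $y(c-b,w)$ for $b=a_{j-1}+a_j$. We have $\deg_{x_0}y<n_0$, and \eqref{sizes} gives $u_j\ge2n_0$ and $Ku_j<p$. So Lemma \ref{wronsk} leaves at most $3n_0K$ values of $b$. Hence $P\in B_j$ with probability at most
$$r/T+3n_0K/n_j\le(r+3)/T.$$

Now let $j\in\{0,1\}$. List the variables of $y_j$ with $w$ first and then the $x_i$ by increasing index. All these indices exceed $j$, and $K_ju_j\le u_{j+1}/2$. The degrees of the variables preceding $x_i$ therefore add up to at most
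$$K_ju_j+\tfrac14(u_2+\dots+u_i)<u_i.$$
All degrees are less than $p$, so Lemma \ref{roth} applies. The point $\pi_j(P)$ has coordinates $x_i=a_i$ and $w=b$, where $b=\alpha-\sum_{i\ne j-1,j}a_i$. If it is not isolated in $Z(y_j,v^{(j)})$, this set contains one of the $r$ axis-parallel lines through it.

For the line in the direction of $w$, this has probability at most $r/(4TK)$ by Lemma \ref{SZ}. For the line in the direction of $x_i$, first choose the other coordinates $a_{i'}$. Except with probability $r/(4TK)$, a derivative as above specializes to a non-zero polynomial in $w$ and $x_i$. It must be divisible by $(w-b)^{u_j}$, which leaves at most $K_j$ values of $b$, and so at most $K_j$ values of $a_i$. Since $K_j/n_i\le1/(TK)$, the point $\pi_j(P)$ fails to be isolated with probability at most $r^2/(TK)\le1/T$.

The total probability of these events is at most $(r+(r-1)(r+3)+2)/T<1$. If none occurs, then near $P$ the set $B$ lies in the union of a fibre of $\pi_0$ and a fibre of $\pi_1$. This proves \eqref{goodP}, and we fix such a point $P$.

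\medskip
\noindent\emph{Step 3: a cohomology class.}
For $O\subset\Z/m\Z$, a \emph{flat of type $O$} is a subspace $S\subset\A^m$ given by $x_i=a_i$ for $i\notin O$, where now the $a_i\in A_i$ are arbitrary. Let $W_S$ be the part of $\bigcap_{i\notin O}W_i$ on which these equations hold. This intersection is the disjoint union of the $W_S$ over all flats of type $O$.

For a plane $S$ of type $\{j-1,j\}$, put
$$s=s_S=w_j+\sum_{i\ne j-1,j}a_i,\qquad G_S=f(s_S).$$
The derivatives $\partial^\nu y_j$ with $\nu<v^{(j)}$ still vanish to order $v^{(j)}$ at the points prescribed in Step 1. By Taylor expansion, for each root $\beta$ of $f$, every $y\in\fa$ can be written as
\begin{equation}\label{taylor}
y=(s-\beta)^{u_j}y'+\sum_{i\ne j-1,j}(x_i-a_i)^{u_i}y_i',
\end{equation}
where $y'$ and the $y_i'$ are polynomials of degree at most $D_l$ in each $x_l$. We draw two consequences.

\smallskip
(a) \emph{$G_S$ is invertible on the intersection of $X$ with a neighbourhood of $W_S$.}

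Let $\Gamma$ be the reduced closure in $W$ of $X\cap\{s=\beta\}$, and suppose that $\omega\in\Gamma\cap W_S$ is a closed point. At $\omega$ the ideal $\cI$ is generated by the functions $y/\mu$ with $y\in\fa$, where $\mu$ is the product of the $x_l^{D_l}$ over the coordinates which are infinite at $\omega$. The functions $y_i'/\mu$ are regular at $\omega$. So \eqref{taylor} and \eqref{tube} give $\cI\cO_{\Gamma,\omega}\subset\fm_\omega\cI\cO_{\Gamma,\omega}$, whence $\cI\cO_{\Gamma,\omega}=0$. This is impossible, since $\cI$ is the unit ideal on the dense subset $X\cap\Gamma$ of $\Gamma$.

\smallskip
(b) \emph{Let $\Lambda\subset S$ be the line obtained by also fixing $x_h=a_h\in A_h$, where $h\in\{j-1,j\}$. Let $s'$ be obtained from $s$ by substituting $a_h$ for $x_h$. Then $f(s)/f(s')$ is regular near $W_\Lambda$ and takes the value $1$ at every point of $W_\Lambda$.}

We have $s-s'=x_h-a_h$ and $u_h\le u_j$, unless $j=0$ and $h=r$. In that case $s-s'=(x_r-a_r)^p$ and $u_r\le p$. So in all cases, at a closed point $\omega\in W_\Lambda$,
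\begin{equation}\label{frob}
(s-s')^{u_j}\in\cF_h\subset\fm_\omega\cI.
\end{equation}
It suffices to show that $(s-\beta)/(s'-\beta)\in1+\fm_\omega$ for every root $\beta$. Now $s'$ is a non-constant polynomial in one coordinate, so it has a value in $\PP^1$ at $\omega$. If this value is not $\beta$, the assertion is clear. Otherwise $\omega$ lies over $\A^m$, and \eqref{taylor} and \eqref{tube} give $\cI\subset((s-\beta)^{u_j})+\fm_\omega\cI$. Hence $\cI\subset((s-\beta)^{u_j})$. By \eqref{frob}, the $u_j$-th power of $(s-s')/(s-\beta)$ lies in $\fm_\omega$. As $W$ is normal, this quotient itself lies in $\fm_\omega$, which proves (b).

\smallskip
In what follows, restriction to a closed subset means the inverse image of an \'etale sheaf. By (a), $G_S$ is a section of $(\iota_*\Gm)|_{W_S}$. By (b) and Hensel's lemma, $f(s)/f(s')$ has a unique $\ell$-th root $\theta_{S,\Lambda}$ in $\Gm|_{W_\Lambda}$ which takes the value $1$ at every point.

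Let $\Lambda$ be a line of type $\{j\}$, and put $c=\sum_{i\ne j}a_i\in\F_p$. It lies in one plane $S^-$ of type $\{j-1,j\}$ and one plane $S^+$ of type $\{j,j+1\}$. For both planes $s'=x_j+c$, except that for $S^+$ with $j=r$ we have $s'=(x_r+c)^p$, and then $f(s')=f(x_r+c)^p$. Define
$$E_\Lambda=\frac{\theta_{S^+,\Lambda}}{\theta_{S^-,\Lambda}}\quad(j\ne r),\qquad
E_\Lambda=\frac{\theta_{S^+,\Lambda}}{\theta_{S^-,\Lambda}}\,f(x_r+c)^{(p-1)/\ell}\quad(j=r).$$
By (a) and (b) this is a section of $(\iota_*\Gm)|_{W_\Lambda}$, and
\begin{equation}\label{edge}
E_\Lambda^\ell=G_{S^+}/G_{S^-}.
\end{equation}

For every point $a\in A_0\times\dots\times A_r$, the $m$ lines through $a$ satisfy
\begin{equation}\label{vertex}
\prod_{\Lambda\ni a}E_\Lambda=1\quad\text{on }W_a.
\end{equation}
Indeed, if $a$ is bad, then $\cI\subset\sum_i\cF_i$ near $a$ by the choice of $y_*$, so $W_a$ is empty by \eqref{tube}. If $a$ is not bad, the product is a section of $\Gm|_{W_a}$ whose $\ell$-th power is $1$, by \eqref{edge}. Its value at every point is $f(a_0+\dots+a_r)^{(p-1)/\ell}=1$, so it equals $1$.

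Let $\cK$ be the complex $\iota_*\Gm\to\iota_*\Gm$ in degrees $0$ and $1$, whose differential $d$ is the $\ell$-th power map. By the Kummer sequence there is a natural morphism $\cK\to R\iota_*\mu_\ell$, which is a quasi-isomorphism over $X$. The extension by zero of $\cK|_{W^\circ}$ is resolved by the Mayer--Vietoris complex of the closed sets $W_i$, namely
$$\bigoplus_O\ \bigoplus_{S\text{ of type }O}\cK|_{W_S}\,e_O.$$
Here the $e_O$ are the standard basis of the exterior algebra on $e_0,\dots,e_r$, and the term of type $O$ is shifted to begin in degree $m-|O|$. In additive notation, the differential sends $\gamma e_O$ to $(-1)^{|O|}(d\gamma)e_O+\gamma\,\partial e_O$, where $\partial$ is the contraction with $\partial e_i=1$, and $\gamma$ is restricted to the smaller flats.

Since $\partial(e_{j-1}\wedge e_j)=e_j-e_{j-1}$, relations \eqref{edge} and \eqref{vertex} say precisely that
$$\xi=\sum_j\ \sum_{\Lambda\text{ of type }\{j\}}E_\Lambda\,e_j\ -\ \sum_j\ \sum_{S\text{ of type }\{j-1,j\}}G_S\,e_{j-1}\wedge e_j$$
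is a global cocycle of degree $m-1$. It defines a class in $H^{m-1}_c(W^\circ,R\iota_*\mu_\ell)$. By Lemma \ref{lef},
\begin{equation}\label{zero}
\text{the image of $\xi$ in $H^{m-1}(X,\Sigma)$ is zero.}
\end{equation}

\medskip
\noindent\emph{Step 4: the class does not vanish near $P$.}
The coordinates of $P$ add up to $\alpha$. If the first one were in $A_0$, then $P$ would be a bad point and would lie in $B_*$, contrary to \eqref{goodP}. So there is one flat through $P$ of each type $O\ni0$, and there are no others.

For such a flat $S$, let $S_P$ be its strict localization at $P$ with $B$ removed, and write $X_P$ for this scheme when $S=\A^m$. The resolution of Step 3 gives a spectral sequence
$$E_1^{c,t}=\bigoplus_{S\ni P,\ \operatorname{codim}S=c}H^t(S_P,\mu_\ell)\ \Longrightarrow\ H^{c+t}(X_P,\Sigma).$$
The restriction of $\xi$ has no component with $c<m-2$. Its image in $E_1^{m-2,1}$ consists, up to sign, of the Kummer classes of the functions $G_S$.

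This image is non-zero. Indeed, on the plane $S$ of type $\{0,1\}$ through $P$, the function $s_S-\alpha$ is a local coordinate at $P$. The function $G_S$ is a unit times a power of it with exponent prime to $\ell$, so $G_S$ is not an $\ell$-th power on $S_P$.

The differentials arriving at position $(m-2,1)$ start at positions $(m-2-t,t)$ with $t\ge1$. These involve the groups $H^t(S_P,\mu_\ell)$ with $\dim S=t+2$. By \eqref{goodP}, near $P$ the set $B\cap S$ has codimension at least $t+1$ in $S$. A strictly local scheme has no higher cohomology, and by semi-purity the cohomology with supports in $B\cap S$ vanishes in degree $t+1$. Hence all these groups are zero.

It follows that $\xi$ has non-zero image in $H^{m-1}(X_P,\Sigma)$. This contradicts \eqref{zero} and proves the proposition. \qed

\subsection{Proof of Theorems \ref{main} and \ref{poly}}

Theorem \ref{main} is the case $f=t$ of Theorem \ref{poly}, so we prove the latter. Let $e$ be the greatest common divisor of the multiplicities of the roots of $f$, and write $f=cf_1^e$ with $f_1\in\F_p[t]$. By assumption $\chi^e$ is non-principal. Let $\ell$ be a prime dividing its order. Then $\ell\mid p-1$, and some root of $f_1$ has multiplicity prime to $\ell$.

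The values $f_1(n)$ for which $\chi(f(n))=\zeta$ all lie in one coset of the $\ell$-th powers in $\F_p^\times$. Multiplying $f_1$ by a constant, we may assume that they are $\ell$-th powers. Let $\mathcal E$ be the set of $n\in(M,M+H]$ with $\chi(f(n))\ne\zeta$.

If $C$ is large enough, our hypotheses give
$$p\ge Un_0^r,\qquad \sigma:=n_0+\dots+n_r\le H/2,\qquad \eta\ge2/L.$$
For each integer $b\in(M,M+H-\sigma]$, apply Proposition \ref{sumset} to $f_1$ with
$$A_0=b+\{0,\dots,n_0-1\},\qquad A_i=\{0,\dots,n_i-1\}\quad(1\le i\le r).$$
It shows that $b+a_0+\dots+a_r\in\mathcal E$ for a proportion at least $\eta$ of the tuples with $0\le a_i<n_i$. For a fixed tuple, this happens for at most $|\mathcal E|$ values of $b$. Therefore $|\mathcal E|\ge\eta(H-\sigma)\ge H/L$. \qed

\subsection{Proof of Corollaries \ref{sums} and \ref{runs}}

When $p\ge L^r$, Theorem \ref{main} applies to every $H\ge p^{2/r}$.

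For Corollary \ref{sums}, fix $r\ge\max(2,2/\epsilon)$. We may assume that $S_\chi(M,H)\neq0$. Let $\zeta$ be a $g$-th root of unity nearest in argument to this sum. At least $H/L$ terms differ from $\zeta$, and each of them has projection at most $\cos(\pi/g)\le1-2/g^2$ on the direction of the sum. So $c(\epsilon)=2/L$ is admissible.

For Corollary \ref{runs} we may assume that $p$ is large. Take $r=\lfloor c(\log p/\log\log p)^{1/3}\rfloor$ with a small absolute $c>0$. Then $r\log L=Cr^3\log r\le\log p$. Hence $\chi$ is not constant on any $H\ge p^{2/r}$ consecutive integers, which is the stated bound. \qed

\begin{thebibliography}{99}

\bibitem{Bon} M.~V. Bondarko. A `fat hyperplane section' weak Lefschetz (in arbitrary characteristic), and Barth-type theorems. Preprint, arXiv:1203.2595.

\bibitem{Bu62} D.~A. Burgess. On character sums and primitive roots. \emph{Proc. London Math. Soc. (3)}, 12:179--192, 1962.

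\bibitem{Bu63} D.~A. Burgess. A note on the distribution of residues and non-residues. \emph{J. London Math. Soc.}, 38:253--256, 1963.

\bibitem{DZZ} Z.~Dong, S.~Zhao, and G.-L. Zhou. Large values of short and long character sums at prescribed endpoints. Preprint, arXiv:2612.07525.

\bibitem{Fal} G.~Faltings. Diophantine approximation on abelian varieties. \emph{Ann. of Math. (2)}, 133:549--576, 1991.

\bibitem{GM} M.~Goresky and R.~MacPherson. \emph{Stratified Morse theory}. Springer, 1988.

\bibitem{GS} A.~Granville and K.~Soundararajan. Large character sums. \emph{J. Amer. Math. Soc.}, 14:365--397, 2001.

\bibitem{HP} B.~Hanson and G.~Petridis. Refined estimates concerning sumsets contained in the roots of unity. \emph{Proc. London Math. Soc. (3)}, 122:353--358, 2021.

\bibitem{Hough} B.~Hough. The resonance method for large character sums. \emph{Mathematika}, 59:87--118, 2013.

\bibitem{Milne} J.~S. Milne. \emph{\'Etale cohomology}. Princeton University Press, 1980.

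\bibitem{Munsch} M.~Munsch. The maximum size of short character sums. arXiv preprint, 2018.

\bibitem{OAI} OpenAI. The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$. Preprint, github.com/openai/math, 2026.

\bibitem{Roth} K.~F. Roth. Rational approximations to algebraic numbers. \emph{Mathematika}, 2:1--20, 1955.

\bibitem{Step} S.~A. Stepanov. On the number of points of a hyperelliptic curve over a finite prime field. \emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 33:1171--1181, 1969.

\bibitem{Tre} E.~Trevi\~no. On the maximum number of consecutive integers on which a character is constant. \emph{Mosc. J. Comb. Number Theory}, 2:56--72, 2012.

\end{thebibliography}

\end{document}
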